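\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\n}{\mathsf{n}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\vt}{\vartheta}
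\newcommand{\pa}{\partial}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Ima}{\operatorname{Im}}

\begin{document}

\title{Soliton equations, theta functions, and non-simple singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a hierarchy of Hirota bilinear equations to every isolated hypersurface singularity of conformal dimension less than $2$, and prove that the total descendant potential is a solution. Such equations were known for simple and simple elliptic singularities. Our class contains all plane curve singularities and all singularities of modality at most $2$. The sum over roots in the Kac--Wakimoto equations is replaced by a theta function built from the periods of the Milnor fiber. We describe the solutions at semisimple points, and recover the Kac--Wakimoto hierarchy in the simple case. For weighted homogeneous singularities of conformal dimension greater than $2$, we show that the positivity on which the construction rests must fail.
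\end{abstract}

\maketitle

\section{Introduction}

The total descendant potential $\D$ of a simple singularity satisfies Hirota bilinear equations of the form
\[
\Res\frac{d\la}{\la}\sum_\alpha a_\alpha\,\Gamma^\alpha(\la)\otimes\Gamma^{-\alpha}(\la)\,(\D\otimes\D)=L\,(\D\otimes\D).
\]
Here $\alpha$ runs over the vanishing cycles, $\Gamma^\alpha$ are vertex operators made from their periods, and $L$ is a Virasoro operator. This is a theorem of Givental and Milanov \cite{GM}, extending \cite{G2}. Frenkel, Givental and Milanov \cite{FGM} computed the coefficients $a_\alpha$ and identified the equations with the principal hierarchy of Kac and Wakimoto \cite{KW}. They also observed that the vertex operators exist for other singularities (see further \cite{BM,M2}).

Outside the simple case the sum is infinite. Milanov \cite{M3}, building on \cite{MST}, has recently obtained convergent equations for the simple elliptic singularities, with one sequence of variables frozen. There the intersection form is still semi-definite. We know of no Hirota equations for a singularity with an indefinite form.

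We shall use equations of a different shape. We require of a function $\Phi$ that
\begin{equation}\label{hirota}
\vt_\la(w+v)\,
e^{\frac12\{w,v\}+\Omega\left(\bD,\ \frac12T[T^{-1}\bD]_--Tg\right)}\
\Phi\Big(\frac{\x+\y}{\sqrt2}\Big)\Phi\Big(\frac{\x-\y}{\sqrt2}\Big)\Big|_{\y=0}
\end{equation}
be \emph{holomorphic at $\la=0$}. The ingredients depend only on the unperturbed singularity $f$ and its primitive form:
\begin{itemize}
\item $H$ is the local algebra, with the residue pairing $(\ ,\ )$ and the Hodge grading operator $\Theta$. The largest eigenvalue of $\Theta$ is $\Delta/2$, where $\Delta$ is the conformal dimension. We put $\{\phi,\phi'\}=(\phi,\Theta\phi')$.
\item $\Omega(g,g')=\Res_z(g(-z),g'(z))$ is the symplectic form on $H((z))$, and $[g]_-$, $[g]_+$ are the polar and regular parts of $g$.
\item $\x$ and $\y=\sum y_kz^k$ lie in $H[z]$, and $\bD=\sum_k D_k(-z)^{-1-k}$, where $D_k=\pa/\pa y_k$.
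\item $T=\big(z^2\pa_z+(\frac32-\Theta)z+\E-\la\big)^{1/2}$, where $\E$ is multiplication by $f$ in $H$, and $v=\Res_z T^{-1}\bD$.
\item $\vt_\la$ runs over certain theta functions on $H$, defined in Section \ref{sec:theta}. Their periods are those of the Milnor fiber $f=\la$, with $f$ stabilized to an \emph{even} number of variables.
\item $w\in H$ and $g\in H[z]$ are formal parameters.
\end{itemize}
The coefficients of $\la^{-1},\la^{-2},\dots$ in \eqref{hirota} are Hirota equations with constant coefficients, in general of infinite order. They have an ancestor form at each point $t$ of the miniversal deformation.

\bigskip

{\bf Theorem.} {\em Let $f$ be an isolated hypersurface singularity of multiplicity $N$ and conformal dimension $\Delta<2$.

{\rm (a)} The total descendant potential of $f$ satisfies the hierarchy \eqref{hirota}.

{\rm (b)} At a semisimple point, the solutions of the ancestor form in $1+\sqrt\hbar\,\C[\y][[\sqrt\hbar]]$ are exactly the functions $\widehat R(\tau_1\cdots\tau_N)$, where $\widehat R$ is Givental's operator and the $\tau_j$ are tau-functions of the KdV hierarchy.

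{\rm (c)} If $f$ is simple, then the hierarchy is equivalent to that of Kac--Wakimoto, in the sense of Corollary \ref{cor:kw}.}

\bigskip

The condition $\Delta<2$ says that the spectrum has width less than $2$. It holds for all singularities of corank at most $2$ and for all those of modality at most $2$. These include the cusps $T_{pqr}$ and the fourteen exceptional unimodal singularities. No homogeneity is assumed, and no variables are frozen.

The proof follows Givental's plan \cite{G2}: regularity in $\la$ is checked at each critical value, where it is reduced to KdV. It needs two new ingredients. One is a positivity property of the periods, which makes the theta series converge (Proposition \ref{prop:pos}). The other is a property of KdV tau-functions under a degenerating double cover (Lemma \ref{lem:local}).

The operator in \eqref{hirota} was suggested by the twist fields of conformal field theory \cite{DFMS}. Theta functions are combined with genus expansions in a similar spirit in \cite{EM}. The heat equation for $\vt_\la$ is of the type found by Weierstrass and by Buchstaber and Leykin \cite{BL} for sigma functions of plane curves.

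We do not obtain equations for $\Delta\ge2$. Proposition \ref{prop:sharp} shows that, for weighted homogeneous $f$ with $\Delta>2$, no choice of holomorphic data restores the positivity. It does not exclude Hirota equations of some other kind.

\medskip

Section 2 constructs the theta functions. Section 3 derives \eqref{hirota} from a Heisenberg algebra and proves (a). Section 4 compares the equations at different points $t$ and proves (b) and (c).

\section{Theta functions from singularities}

\subsection{Periods}

Adding squares of new variables does not change the Frobenius structure, so we let $f$ depend on $2l$ variables. Let $f_t$ be a miniversal deformation, and let $\omega$ be a primitive form constructed as in \cite[Chapter 11]{He}. We identify the tangent spaces with $H$ by flat vector fields $\pa_a$, with $\Theta\pa_a=\theta_a\pa_a$. The spectrum of $f$ consists of the numbers $l-1-\theta_a$. Except in Proposition \ref{prop:sharp} we assume $\Delta<2$, that is, $|\theta_a|<1$. Write $H=H_+\oplus H_0\oplus H_-$ according to the sign of $\theta_a$.

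From now on $\E=E\bullet_t$ is multiplication by the Euler field. Its eigenvalues are the critical values $u_1,\dots,u_N$ of $f_t$. We call $t$ \emph{semisimple} if they are distinct, and then denote by $e_j$ an orthonormal eigenbasis. The variable $\la$ lies in a small disc $|\la|\le\rho$, and $t$ is so small that all $|u_j|<\rho$.

Let $Q$ be the middle homology lattice of the Milnor fiber $f_t=\la$, and $\h=Q\otimes\C$. The intersection form $\langle\ ,\ \rangle$ is skew-symmetric; let $\h_0$ be its radical. For $\alpha\in\h$ define $J_\alpha(t,\la)\in H$ by
\begin{equation}\label{period}
(J_\alpha,\pa_a)=-(2\pi)^{-l}\pa_a\pa_\la^{l-1}\int_\alpha d^{-1}\omega=\pa_\la^{l-1}\int_\alpha\frac{\omega_a}{df_t}.
\end{equation}
The holomorphic forms $\omega_a$ are a basis of the Brieskorn lattice. In the notation of \cite{FGM}, $J$ would be $I^{(-1/2)}$. By the construction in \cite{He},
\begin{equation}\label{ode}
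(\la-\E)\pa_\la J_\alpha=\Theta J_\alpha,\qquad \pa_aJ_\alpha=-\pa_a\bullet\pa_\la J_\alpha,
\end{equation}
and at $t=0$ we have $(J_\alpha,\pa_a)=O(|\la|^{-\theta_a-\delta})$ in sectors, for every $\delta>0$.

Off the discriminant the map $J:\h\to H$ is bijective. Indeed, the periods of the forms $\omega_a/df_t$ form an invertible matrix, and the $l-1$ derivatives multiply it by the invertible operators $(\la-\E)^{-1}(\Theta+k)$, $k=l-1,\dots,1$.

Let $t$ be semisimple and $\ep=\la-u_j$. The first equation in \eqref{ode} has the nilpotent residue $\mathcal N=\{e_j,\cdot\}e_j$ at $\ep=0$. Hence
\begin{equation}\label{node}
J=Y(\ep)\,\ep^{\mathcal N}C,\qquad Y\text{ holomorphic},\quad Y(0)=1,\quad C\text{ constant}.
\end{equation}
By the Morse lemma, the suitably oriented vanishing cycle $\beta$ has a holomorphic period with $J_\beta(u_j)=e_j$. By \eqref{ode} the pairings $\{J_\alpha,J_{\alpha'}\}$ are constant. So the local monodromy is $J_\alpha\mapsto J_\alpha+2\pi i\{J_\beta,J_\alpha\}J_\beta$. Comparing with the Picard--Lefschetz formula, and fixing the sign of the intersection form accordingly, we get
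\begin{equation}\label{form}
\langle\alpha,\alpha'\rangle=2\pi i\,\{J_\alpha,J_{\alpha'}\}.
\end{equation}
In particular $J$ restricts to a constant isomorphism $\h_0\to H_0$.

\subsection{Positivity}

\begin{proposition}\label{prop:pos}
For all small $(t,\la)$ off the discriminant, the Hermitian form $i\langle\alpha,\bar\alpha\rangle$ is definite on $J^{-1}(H_+)$.
\end{proposition}

\begin{proof}
\emph{Step 1: a projective model.} Put $m=2l-1$. As in \cite{SS}, we may take $f$ to be a polynomial of large degree whose projective zero set is smooth away from the origin. We may also take $f_t-f$ to be a combination of monomials $\psi_b$ representing a basis of $H$. Since $\deg f$ is large, the forms $\psi_b\,dx/df_t$ are holomorphic on the projective closure of $f_t=\la$. The $m$-th cohomology groups $\HH$ of these hypersurfaces form a polarized variation of Hodge structure. Denote its Hodge filtration by $\sF$ and its Hodge norm by $\|\cdot\|$.

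The forms $\psi_b\,dx$ are a basis of the Brieskorn lattice, so the restriction $\HH\to\h^*$ is onto. By Poincar\'e duality $\h\subset\HH$. The kernel $\II=\h^\perp$ consists of the classes of cycles avoiding the Milnor ball. It is a constant local system, and $\II\cap\h=\h_0$.

Express $\omega_a$ through the $\psi_b\,dx$ with coefficients holomorphic in $(t,\la)$, and apply $\pa_\la^{l-1}$. By Griffiths transversality, $(J,\pa_a)$ is the restriction of a section of $\sF^l$ whose periods over $\II$ are holomorphic at the origin. By \eqref{form}, we thus obtain sections
\begin{equation}\label{lift}
\tilde\phi=J^{-1}\phi+\iota_\phi\in\sF^l,\qquad \iota_\phi\in\II,
\end{equation}
linear in $\phi\in H_+\oplus H_-$, such that $\iota_\phi$ modulo $\h_0$ is holomorphic at the origin.

\emph{Step 2: the line $t=0$.} Let $\sF_{\lim}$ be the limit filtration of \cite{Sch} as $\la\to0$. The restriction $\HH\to\h^*$ is a morphism of mixed Hodge structures, and the Hodge filtration of $\h^*$ is described by the spectrum \cite{SS}. Since $|\theta_a|<1$, we have $\sF^{l+1}\h^*=0$, and the part of $\h^*$ with monodromy eigenvalue $1$ has type $(l,l)$ and dimension $\dim H_0$. Therefore $\h=\h_{\ne1}\oplus\h_0$, where $\h_{\ne 1}$ corresponds to the other eigenvalues, and
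\[
\sF^{l+1}_{\lim}\subset\II,\qquad \h_0\cap\sF^l_{\lim}=0 .
\]
The substructure $\II$ is monodromy invariant. So it has weights at most $m$, and its quotient $\II/\h_0$ by the radical is a polarized Hodge structure of weight $m$. In particular the form $\langle v,\bar v'\rangle$ is non-degenerate on $\sF^{l+1}_{\lim}$.

Let $\phi\in H_-$ and decompose $\tilde\phi(0,\la)$ in $\h_{\ne1}\oplus\II$. The first component is $O(|\la|^\delta)$ for some $\delta>0$, by the estimate following \eqref{ode}. The second is meromorphic, by regularity of the Gauss--Manin connection, and it is holomorphic modulo $\h_0$. If it had a pole, the leading coefficient would lie in $\h_0\cap\sF^l_{\lim}=0$. Hence $\tilde\phi(0,\la)$ has a limit $v_\phi\in\II\cap\sF^l_{\lim}$, congruent to $\iota_\phi(0)$ modulo $\h_0$.

\emph{Step 3: a uniform estimate.} Let $v\in\II\cap\sF^p_{\lim}$, and let $v^q$ be its Hodge components of type $(q,m-q)$. We claim that
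\begin{equation}\label{small}
\|v\|=O(1),\qquad \|v^q\|\to0\ \ (q<p),\qquad\text{as }(t,\la)\to0 .
\end{equation}
Write the flat connection in the $\la$-direction as $D'+D''+\kappa+\kappa^*$, where $\kappa$ is the Higgs field. Flatness of $v$ gives $D'v^q=-\kappa v^{q+1}$ and $D''v^q=-\kappa^*v^{q-1}$. Together with $D''\kappa=0$ this yields
\[
\pa_\la\pa_{\bar\la}\|v^q\|^2=\|\kappa v^{q+1}\|^2+\|\kappa^*v^q\|^2+\|\kappa v^q\|^2+\|\kappa^*v^{q-1}\|^2\ge0 .
\]
An invariant flat section has bounded norm near a puncture \cite[\S6]{Sch}. So, for each $t$, the function $\|v^q\|^2$ obeys the maximum principle on discs containing the critical values. Its upper limit at the origin is therefore at most $\max_{|\la|=r}\|v^q(0,\la)\|^2$, for every small $r$.

It remains to consider $t=0$. After a finite base change, $\sF^p$ extends to a subbundle of the canonical extension, with fiber $\sF^p_{\lim}$. Sections of that extension have norms of logarithmic growth \cite{Sch}. Thus $v$ differs from a section of $\sF^p$ by a term of norm $O(|\la|^\delta)$. This proves \eqref{small}.

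\emph{Step 4: conclusion.} Let $\psi$ range over a unit sphere in $H_+$, and let $(t,\la)\to0$. As $\sF^l$ is isotropic, \eqref{form} and \eqref{lift} give $\langle\iota_\phi,\iota_\psi\rangle=-2\pi i\{\phi,\psi\}$. For $\phi\in H_-$ it follows that $\langle v_\phi,\tilde\psi\rangle\to-2\pi i\{\phi,\psi\}$. But $\langle v_\phi,\tilde\psi\rangle=o(\|\tilde\psi\|)$ by \eqref{small}. The pairing of $H_-$ with $H_+$ is perfect, so $\|\tilde\psi\|\to\infty$ uniformly in $\psi$.

Next take a basis $v_a$ of $\sF^{l+1}_{\lim}$, and let $v_a'$ be the Hodge projection of $v_a$ to $\sF^{l+1}$. By \eqref{small}, the $v'_a$ are bounded, and $\langle v_a',\bar v_b'\rangle$ tends to an invertible matrix. So they form a basis of $\sF^{l+1}$. Moreover $\langle\tilde\psi,\bar v'_a\rangle=O(1)+o(\|\tilde\psi\|)$, because $\bar v_a\in\II$. Hence the projection of $\tilde\psi$ to $\sF^{l+1}$ has norm $o(\|\tilde\psi\|)$. The Hodge--Riemann relations now give
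\[
i\big\langle J^{-1}\psi,\overline{J^{-1}\psi}\big\rangle=i\big\langle\tilde\psi,\overline{\tilde\psi}\big\rangle+O(1)=\pm(1+o(1))\|\tilde\psi\|^2,
\]
with a fixed sign.
\end{proof}

We shrink $\rho$ and the range of $t$ so that the proposition applies. Let $\Lambda\subset Q$ be a maximal isotropic sublattice. Off the discriminant, the proposition implies
\begin{equation}\label{transv}
H=H_+\oplus J(\Lambda\otimes\C).
\end{equation}
Choose $\alpha_k\in\Lambda\otimes\R$ and $\gamma_k\in Q\otimes\R$ forming a symplectic basis modulo $\h_0$, with $\langle\alpha_k,\gamma_k\rangle=1$. Then $J_{\gamma_k}\equiv\sum B_{kk'}J_{\alpha_{k'}}$ modulo $H_+\oplus H_0$. The matrix $B$ is symmetric, and the Hermitian form of the proposition has the matrix $2\Ima B$.

\begin{lemma}\label{lem:node}
The matrix $\Ima B$ is positive definite. If $t$ is semisimple and $\Lambda$ contains the cycle $\beta$ vanishing at $u_j$, then \eqref{transv} holds also at $\la=u_j$.
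\end{lemma}

\begin{proof}
For $N=1$ we have $H=H_0$ and there is nothing to prove. Otherwise $\beta\notin\h_0$, because the Dynkin diagram is connected \cite{AGV}, and we can take $\alpha_1=\beta$. By \eqref{node}, the vectors $J_{\alpha_k}$ and
\[
\tilde J_k=J_{\gamma_k}-\delta_{k1}\frac{\log\ep}{2\pi i}J_\beta
\]
are holomorphic, and they form a basis of $H/H_0$ even at $\ep=0$. So $B^0_{kk'}=B_{kk'}-\delta_{k1}\delta_{k'1}\frac{\log\ep}{2\pi i}$ is meromorphic.

For a real vector $x$, the imaginary part of $x^tB^0x$ is bounded on one side by a multiple of $\log|\ep|$. This excludes a pole. Hence $B^0$ is holomorphic and $\Ima B_{11}\to+\infty$. This fixes the sign on the whole complement of the discriminant, which is connected. The relations $\tilde J_k\equiv\sum B^0_{kk'}J_{\alpha_{k'}}$ persist at $\ep=0$ and give \eqref{transv} there.
\end{proof}

\subsection{Theta functions}\label{sec:theta}

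Let $\W$ be the algebra generated by $H$ with the relations $[\phi,\phi']=\{\phi,\phi'\}$. An entire function $\vt$ on $H$ defines a linear functional $W\mapsto\vt[W]$ on $\W$ by the rule $\vt[e^v]=\vt(v)$. Since $e^ve^{v'}=e^{\{v,v'\}/2}e^{v+v'}$, the functional $\vt[\,\cdot\,e^{v'}]$ again comes from an entire function.

Let $\chi:Q\to\{\pm1\}$ satisfy $\chi(\alpha+\alpha')=(-1)^{\langle\alpha,\alpha'\rangle}\chi(\alpha)\chi(\alpha')$ and equal $-1$ on a distinguished basis. It is invariant under the Picard--Lefschetz transformations, so it equals $-1$ on all vanishing cycles. By \eqref{form}, $\alpha\mapsto\chi(\alpha)e^{2\pi iJ_\alpha}$ is a homomorphism.

Choose any $p\in H_0$ such that $e^{2\pi i(p,J_\alpha)}=\chi(\alpha)$ on $Q\cap\h_0$. For fixed $t$, a \emph{theta function} is a family $\vt=\vt_\la$ of entire functions on $H$, holomorphic and a priori multivalued in $\la\ne u_j$, such that
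\begin{align}
\vt[\phi W]&=(p,\phi)\,\vt[W]\qquad(\phi\in H_+\oplus H_0),\label{T1}\\
\vt[We^{2\pi iJ_\alpha}]&=\chi(\alpha)\,\vt[W]\qquad(\alpha\in Q),\label{T2}\\
\pa_\la\vt[W]&=\vt[WK].\label{T3}
\end{align}
Here, with $\phi_a$ and $\phi^a$ dual bases of $H$,
\[
K=\frac12\sum_a\big((\la-\E)^{-1}\phi_a\big)\phi^a-\frac18\operatorname{tr}(\la-\E)^{-1}=\sum_j\frac{e_j^2-\frac14}{2(\la-u_j)} .
\]
The last expression applies to semisimple $t$. Condition \eqref{T1} says that $\vt(v)=e^{(p,v)-\{v_+,v_-\}/2}\sigma(v_-)$ for some function $\sigma$ on $H_-$. Condition \eqref{T2} is then the usual quasi-periodicity of a sigma function.

To construct theta functions, let $\nu$ be a linear form on $\Lambda$ with $e^{2\pi i\nu}=\chi|_\Lambda$ and $\nu=(p,J)$ on $\h_0$. Using \eqref{transv}, put
\[
G_\nu(v_++J_\alpha)=e^{\nu(\alpha)-\{v_+,J_\alpha\}/2},\qquad v_+\in H_+,\ \alpha\in\Lambda\otimes\C .
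\]
This function satisfies \eqref{T1}, $G_\nu[1]=1$, and $G_\nu[WJ_\alpha]=\nu(\alpha)G_\nu[W]$ for $\alpha\in\Lambda$. Every solution of \eqref{T1} and \eqref{T2} has a Fourier expansion $\vt=\sum_\nu c_\nu G_\nu$.

Conversely, consider the series $\sum_{\alpha\in Q/\Lambda}\chi(\alpha)G_\nu[\,\cdot\,e^{2\pi iJ_\alpha}]$. For $\alpha\equiv\sum k_a\gamma_a$ modulo $\Lambda\otimes\R$, its term has size $\exp(-\pi\Ima k^tBk+O(|k|))$. By Lemma \ref{lem:node} it converges to a solution with $c_\nu=1$. Finitely many of these series form a basis of all solutions. So the solutions form a non-zero holomorphic vector bundle over the complement of the discriminant.

By \eqref{ode} we have $\pa_\la J_\alpha=[K,J_\alpha]$. Hence the operator $\vt\mapsto\pa_\la\vt-\vt[\,\cdot\,K]$ commutes with right multiplication by $e^{J_\alpha}$. It also commutes with left multiplications, so it is a connection on this bundle. Theta functions are its flat sections.

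\begin{lemma}\label{lem:fourier}
Let $t$ be semisimple, $\beta\in\Lambda$ the cycle vanishing at $u_j$, and $\vt=\sum c_\nu G_\nu$ a theta function. Put $n=\nu(\beta)\in\Z+\frac12$. Then $G_\nu$ is holomorphic at $\ep=0$, and $c_\nu$ is either zero or $\ep^{(n^2-1/4)/2}$ times an invertible holomorphic function.
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{lem:node}. The Fourier projections are averages of right multiplications by $e^{J_\alpha}$, so each $c_\nu G_\nu$ satisfies \eqref{T3}. Taking $W=1$ gives $\pa_\la c_\nu=c_\nu G_\nu[K]$. As $J_\beta(u_j)=e_j$, the function $G_\nu[K]$ has residue $(n^2-\frac14)/2$.
\end{proof}

Note that this exponent is a non-negative integer. We finish the section by showing that the bound on $\Delta$ cannot be raised.

\begin{proposition}\label{prop:sharp}
Let $f$ be weighted homogeneous with $\Delta>2$, and let $f_t-f$ be a generic linear form. Over $\C\setminus\{u_1,\dots,u_N\}$, the flat bundle $\h/\h_0$ has no holomorphic Lagrangian subbundle on which $i\langle\alpha,\bar\alpha\rangle$ is definite.
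\end{proposition}

\begin{proof}
Such a subbundle would define a polarized variation of Hodge structure with two Hodge summands. The local system $\h/\h_0$ is irreducible, by the Picard--Lefschetz formula and the connectedness of the Dynkin diagram. By \cite[Proposition 1.13]{De}, it carries at most one polarizable variation of Hodge structure, up to renumbering.

It does carry one, coming from the closures of the fibers in weighted projective space. Its Hodge numbers count the $\theta_a$ in consecutive open intervals $(k,k+1)$ \cite{St}. Since $H$ is generated by elements of degree at most $\frac12$, the $\theta_a$ fill $[-\Delta/2,\Delta/2]$ with gaps at most $\frac12$. So at least four Hodge numbers are non-zero, a contradiction.
\end{proof}

\section{The hierarchy}

\subsection{A Heisenberg algebra depending on $\la$}

On the Fock space $\F=\C[\y]$ an element $g\in H((z))$ acts by $\widehat g=\Omega([g]_-,\y)-\pa_{[g]_+}$, so that $[\widehat g,\widehat g']=\Omega(g,g')$. Put
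\[
X=z^2\pa_z+(\tfrac32-\Theta)z+\E .
\]
This is $\ell_tz$, where $\ell_t$ is the energy operator of \cite{FGM}. It is self-adjoint for the form $\Omega(\cdot,z\,\cdot)$, and $[z^{-1},X]=1$.

Since $X-\E$ raises the order in $z$, the square root $T=(X-\la)^{1/2}$ is defined for $\la\ne u_j$ and is an automorphism of each $z^kH[[z]]$. Near $|\la|=\rho$ we take $T=(-\la)^{1/2}(1-X/\la)^{1/2}$, and elsewhere we continue analytically. From $z^{-1}T=Tz^{-1}+\frac12T^{-1}$ we find that the operators $A(g)=\widehat{Tg}$ satisfy
\begin{equation}\label{heis}
[A(g),A(g')]=\Omega(g,z\sD g'),\qquad \sD=(X-\la)z^{-1}+\tfrac12=z\pa_z+1-\Theta+\frac{\E-\la}z .
\end{equation}
These relations are polynomial in $\la$. Let $\bA$ be the $\C[\la]$-algebra they define.

The operators $A(g)$ with $g\in H[[z]]$ annihilate $1$. Those with $g\in z^{-1}H[z^{-1}]$ generate an algebra over which $\F$ is free with the generator $1$. By \eqref{heis}, $[A(z^{-1}\phi),A(z^{-1}\phi')]=\{\phi,\phi'\}$, and the $A(g)$ with $g\in z^{-2}H[z^{-1}]$ are central in this algebra. Writing $\phi$ for $A(z^{-1}\phi)$, we obtain
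\begin{equation}\label{quot}
\F\big/A(z^{-2}H[z^{-1}])\F\cong\W .
\end{equation}
For $\ba\in\bA$, let $\pi(\ba)$ be the class of $\ba\cdot1$. It is computed by normal ordering with \eqref{heis}, so $\pi$ maps $\bA$ to $\W[\la]$.

A theta function now defines a functional $Z$ on $\F$ by $Z(\ba\cdot1)=\vt[\pi(\ba)]$. Call an even polynomial $F\in\F$ \emph{admissible at $t$} if, for all theta functions and all $\ba\in\bA$, the function $Z(\ba F)$ extends holomorphically from the circle $|\la|=\rho$ to the disc. Because $F$ is even, the sign of $T$ does not matter. For $\Phi\in\F[[\sqrt\hbar]]$ put
\[
\Phi^{(2)}(\x,\y)=\Phi\Big(\frac{\x+\y}{\sqrt2}\Big)\Phi\Big(\frac{\x-\y}{\sqrt2}\Big).
\]
We say that $\Phi$ \emph{solves the hierarchy at $t$} if the coefficient of each monomial in $\x$ and $\sqrt\hbar$ in $\Phi^{(2)}$ is admissible.

At $t=0$ this is condition \eqref{hirota}. Indeed, by normal ordering it suffices to take for $\ba$ the coefficients of $e^{A(w/z)}e^{A(g)}$, with $w\in H$ and $g\in H[z]$. Treat $\bD$ as a constant vector and put $g'=[T^{-1}\bD]_-$. Then $[Tg']_-=\bD$, and so
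\[
e^{A(g)}e^{\Omega(\bD,\y)}=e^{\Omega(\bD,\frac12Tg'-Tg)}e^{A(g')}\cdot1 .
\]
The class of $A(g')$ in $\W$ is $v$, and $\vt[e^we^v]=e^{\{w,v\}/2}\vt(w+v)$. This gives the symbol in \eqref{hirota}.

\medskip

\noindent{\em Example.} If $f$ is weighted homogeneous, then $\E=0$ at $t=0$, and \eqref{T3} becomes
\[
\vt_\la(v)=\la^{c}\,\vt_1(\la^{-\Theta}v),\qquad c=\tfrac12(p,p)+\tfrac12\sum_{\theta_a>0}\theta_a-\tfrac N8 .
\]
Put $b_k=(\frac12)_k/k!$ and $\tilde D_k=b_k(\frac12+\Theta)_k\la^{-k}D_k$, where $(x)_k$ is the rising factorial. The binomial series for $T^{\pm1}$ give $v=-(-\la)^{-1/2}\sum_k\tilde D_k$ and
\[
\Omega\big(\bD,T[T^{-1}\bD]_-\big)=\frac1\la\sum_{k,k'}\frac{k+\frac12}{k+k'+1}\big((k'+\tfrac12-\Theta)\tilde D_k,\tilde D_{k'}\big).
\]
For $A_1$ take $p=\frac12$ and $w=g=0$. The even part of the coefficient of $\la^{-2}$ is $-\frac1{192}(D_0^4-6D_0D_1)$, which is the KdV equation. For $A_2$, $\sigma$ is the equianharmonic Weierstrass function, and the coefficient of $w^3\la^{-1}$ with $w\in H_-$ is the Boussinesq equation.

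\subsection{Vertex operators}

Let $t$ be semisimple. Givental's series $R\in\operatorname{Hom}(\C^N,H)[[z]]$ is symplectic, $R(0)$ is the frame $e_j$, and
\[
XR=R\ \bigoplus_j\big(z^2\pa_z+\tfrac32z+u_j\big);
\]
see \cite{G1}, \cite[\S2]{GM}, where our $R$ is written $\Psi R$. Its quantization is the isomorphism $\widehat R:\F_1\otimes\dots\otimes\F_N\to\F$ with $\widehat R\,1=1$ and $\widehat R\,\widehat g=\widehat{Rg}\,\widehat R$. Each $\F_j$ is the Fock space of $\C((z))$. We use $R$ to regard $A(g)$, for $g$ in the $j$-th block, as an element of $\bA$.

Consider one block, and identify $z^k$ with $\sqrt\pi\,\xi^{k+1/2}/\Gamma(k+\frac32)$. Then
\[
X=u_j+\xi,\qquad z^{-1}=\pa_\xi,\qquad T=\sqrt{\xi-\ep},\qquad\Omega(g,g')=\Res_{\xi=0}g'\,dg .
\]
The operators $a_m=\widehat{\xi^m}$, $m\in\Z+\frac12$, satisfy $[a_m,a_{-m}]=m$. With $\eta=\xi^{1/2}$, put
\[
\Gamma(\eta)=\sum_{k\in\Z}\Gamma_k\eta^{-k}=\exp\Big(\sum_{m>0}\frac{a_{-m}\xi^m}m\Big)\exp\Big(-\sum_{m>0}\frac{a_m\xi^{-m}}m\Big).
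\]
The KdV hierarchy for $\tau$ says that $\Gamma_k\tau^{(2)}=0$ for all odd $k>0$, where $\Gamma$ acts on $\y$ \cite[\S4]{GM}.

The $\Gamma_k$ are neutral fermions: $\Gamma_k\Gamma_{k'}+\Gamma_{k'}\Gamma_k=2(-1)^k\delta_{k+k',0}$. The vectors $\Gamma_{-k_1}\cdots\Gamma_{-k_r}1$ with $k_1>\dots>k_r>0$ are the Schur $Q$-functions, and they form a basis of $\F_j$ \cite[III.8]{Mac}. Hence the common kernel $\K$ of the $\Gamma_k$ with odd $k>0$ is spanned by those basis vectors for which all the indices are even. It consists of even polynomials.

The operators $A_k=A(\xi^{-k-1/2})$, $k\ge0$, commute. Every $F\in\F_j$ can be written uniquely as $P_F(A_0,A_1,\dots)\cdot1$. For even $F$ the polynomial $P_F$ has coefficients in $\C[\ep^{\pm1}]$. Put $\cO=\C[A_0,A_1,\dots][[\ep]]$ and
\[
\n=A\big((\xi-\ep)^{-1/2}\big)=\sum_{k\ge0}b_k\ep^kA_k\in\cO,\qquad b_k=(\tfrac12)_k/k!\,.
\]

\begin{lemma}\label{lem:local}
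If $F\in\K$ and $n\in\Z+\frac12$, then
\[
\ep^{(n^2-1/4)/2}P_F\in\cO+(\n-n)\,\cO[\ep^{-1}] .
\]
\end{lemma}

\begin{proof}
The function $\zeta=\eta/\sqrt{\eta^2-\ep}$ is an odd local coordinate at $\eta=0$. The functions $T\xi^{-k-1/2}=\zeta^{-1}\big((1-\zeta^{-2})/\ep\big)^k$ form a basis of the odd polynomials in $\zeta^{-1}$.

The first exponent in $\Gamma(\eta)$ is the quantization of the function $\log\frac{\eta'+\eta}{\eta'-\eta}$ of $\eta'$. We write this function as $U_\zeta+c(\eta',\eta)$, where $U_\zeta=\log\frac{\zeta'+\zeta}{\zeta'-\zeta}$. The function $c$ is regular, symmetric, and odd in $\eta'$, so its quantization annihilates $1$. Also $e^{c(\eta,\eta)}=d\log\zeta/d\log\eta=1-\zeta^2$. The Campbell--Hausdorff formula gives
\begin{equation}\label{gas}
\Gamma(\eta_1)\cdots\Gamma(\eta_k)\,1=\prod_{a<b}\frac{\zeta_a-\zeta_b}{\zeta_a+\zeta_b}\ \prod_a\sqrt{1-\zeta_a^2}\ e^{\widehat U_{\zeta_a}}\cdot1 .
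\end{equation}

Now put $s=\frac{1+\zeta}{1-\zeta}$. Then $\xi=-\ep(s-1)^2/(4s)$, the map $\eta\mapsto-\eta$ becomes $s\mapsto1/s$, and
\[
U_\zeta=\log s+\sum_{m\ge1}(s^m-s^{-m})\frac{(s')^{-m}}m .
\]
To express $\widehat U_\zeta$ through the $A_k$, expand in powers of $\ep/\xi'$, with $1/s'=-\ep/(4\xi')+\cdots$. The constant function $1$ becomes $\n$. The function $(s')^{-m}/m$ becomes $\ep^mL_m$, where $L_m\in\cO$ is congruent modulo $\ep$ to a non-zero multiple of $A_m$. Thus $\cO=\C[\n,L_1,L_2,\dots][[\ep]]$.

Substitute $\n=n$. The coefficient in \eqref{gas} of a monomial in the $L_m$ is a constant multiple of
\begin{equation}\label{coef}
\prod_{a<b}\frac{s_a-s_b}{s_as_b-1}\ \prod_a\frac{s_a^{n+1/2}}{1+s_a}
\end{equation}
times a product of sums $\sum_a\ep^m(s_a^m-s_a^{-m})$. This is a rational function of the $s_a$, since $n+\frac12\in\Z$.

The space $\K$ is spanned by the coefficients of the part of \eqref{gas} which is even in each $\eta_a$. So we average over $s_a\mapsto1/s_a$, and obtain a rational function of the $\xi_a$. The simple poles at $s_a=-1$ disappear, because an invariant function has even order there. After multiplication by $\prod_{a<b}(\xi_a-\xi_b)$ we are left with a polynomial in the $\xi_a$ over $\C[\ep^{\pm1}]$.

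Fix distinct non-zero $\xi_a$ and let $\ep\to0$. In each term of the average, $s_a$ is of order $\ep^{-\delta_a}$ with $\delta_a=\pm1$. The sums $\ep^m(s_a^m-s_a^{-m})$ stay bounded. With $S=\sum\delta_a$, the order of \eqref{coef} in $\ep$ is
\[
\sum_{a<b}\delta_a\delta_b+\sum_a(\tfrac12-n\delta_a)=\tfrac12S^2-nS .
\]
Adding $(n^2-\frac14)/2$ gives $((S-n)^2-\frac14)/2\ge0$. So $\ep^{(n^2-1/4)/2}$ times our polynomial contains no negative powers of $\ep$. This remains true after we divide by $\prod(\xi_a-\xi_b)$ and expand in $|\xi_1|>\dots>|\xi_k|$.
\end{proof}

\subsection{The total descendant potential}

\begin{theorem}\label{thm:adm}
At a semisimple point, every element of $\widehat R(\K^{\otimes N})$ is admissible.
\end{theorem}

\begin{proof}
Let $F=\widehat R(F_1\cdots F_N)$ with $F_k\in\K$. Then $F=P\cdot1$ with $P=\prod P_{F_k}$. Continue $Z(\ba F)$ along any path to a neighborhood of $u_j$. Let $\beta$ be the cycle vanishing along this path, and choose $\Lambda\ni\beta$. Then
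\begin{equation}\label{sum}
Z(\ba F)=\sum_\nu c_\nu G_\nu[\pi(\ba P)] .
\end{equation}
By Lemma \ref{lem:fourier}, each term is meromorphic at $\ep=0$. To compute its Laurent series we extend $\pi$ to $\bA[[\ep]]$, which contains the element $\n$ of the $j$-th block. We claim that
\begin{equation}\label{central}
\pi(\ba'\n)=\pi(\ba')J_\beta\qquad(\ba'\in\bA[[\ep]]).
\end{equation}

We have $\n=A(g)$, where $g=R(\xi-\ep)^{-1/2}=\sum g_kz^k$ satisfies
\[
\sD g=0,\qquad\pa_\la g=-z^{-1}g .
\]
By the first equation and \eqref{heis}, $\n$ is central. Normal ordering $\ba'$ first, we find $\pi(\ba'\n)=\pi(\ba')g_{-1}$. The coefficients of $z^{-1}$ in the two equations give $\Theta g_{-1}=(\E-\la)g_0$ and $\pa_\la g_{-1}=-g_0$. So $g_{-1}$ is a power series solution of \eqref{ode}, equal to $e_j$ at $\ep=0$. Such a solution is unique, since $\mathcal N$ is nilpotent. Hence $g_{-1}=J_\beta$, which proves \eqref{central}.

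It follows that $G_\nu\circ\pi$ vanishes on multiples of $\n-n$, where $n=\nu(\beta)$. The factors $P_{F_k}$ with $k\ne j$ are holomorphic at $\ep=0$. By Lemma \ref{lem:fourier}, $c_\nu$ is divisible by $\ep^{(n^2-1/4)/2}$. So Lemma \ref{lem:local}, applied to $F_j$, shows that each term of \eqref{sum} is holomorphic at $\ep=0$.

The series converges uniformly on small circles around $u_j$. Its sum is therefore single-valued and holomorphic near $u_j$. This holds for all $j$ and all paths, so $Z(\ba F)$ is holomorphic in the disc.
\end{proof}

Let $\A_t$ be the total ancestor potential, written in the variable $\y=(\mathbf q+z)/\sqrt\hbar$. It belongs to $1+\sqrt\hbar\,\F[[\sqrt\hbar]]$. At semisimple points it is defined by $\A_t=\widehat R(\tau_1\cdots\tau_N)$, where each $\tau_j$ is a rescaled and translated Witten--Kontsevich function \cite{G1}. By \cite{Ko} these are KdV tau-functions. The coefficients of $\A_t$ extend holomorphically to all $t$ \cite{M1}. With the calibration normalized by $S_0=1$, the total descendant potential is $\D=\A_0$, up to a constant factor.

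\begin{corollary}\label{cor:main}
For every $t$, the function $\A_t$ solves the hierarchy at $t$. In particular $\D$ satisfies \eqref{hirota}.
\end{corollary}

\begin{proof}
The change of variables in $\Phi^{(2)}$ is orthogonal, so $(\widehat R\Phi)^{(2)}=(\widehat R\otimes\widehat R)\Phi^{(2)}$. Hence, for any KdV tau-functions $\tau_j$, the coefficients of $(\widehat R\prod\tau_j)^{(2)}$ lie in $\widehat R(\K^{\otimes N})$. Theorem \ref{thm:adm} settles the semisimple case.

Given a theta function at an arbitrary $t$, extend its value at $\la=\rho$ to a holomorphic section over nearby $t$, and solve \eqref{T3}. For a coefficient $F$ of $\A_t^{(2)}$, the function $Z(\ba F)$ is continuous in $t$ along the circle $|\la|=\rho$. For a dense set of $t$ it is single-valued and has no negative Fourier modes. So this holds for all $t$.
\end{proof}

This proves part (a) of the Theorem.

\section{Solutions of the hierarchy}

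We first check that the hierarchy at $t$ is the ancestor form of \eqref{hirota}. Let $S_t$ be the calibration, so that $z\pa_aS_t=\pa_a\bullet S_t$ and $S_0=1$. Its quantization satisfies $\pa_a\widehat S_t=M_a\widehat S_t$, where
\[
M_a=-\tfrac12(\pa_a\bullet y_0,y_0)-\sum_k(\pa_a\bullet y_{k+1},\pa/\pa y_k).
\]

\begin{lemma}
Every theta function at $t=0$ extends to a holomorphic family of theta functions such that $Z_t\widehat S_t=Z_0$ and $A_t(S_tg)\widehat S_t=\widehat S_tA_0(g)$, as power series in $t$.
\end{lemma}

\begin{proof}
The operators $\pa_a-\pa_a\bullet/z$ commute with $X$, hence with $T$. This gives the second identity. It also shows that the flat connection $\pa_a-M_a$ descends to \eqref{quot}. There it sends a constant $W$ to $WK_a$, where $K_a$ is the class of $\frac12(\pa_a\bullet y_0,y_0)$.

At a semisimple point, $Tz^{-1}e_j=r z^{-1}e_j+\psi+O(z)$ with $r^2=u_j-\la$. The relation $T^2=X-\la$ gives $r(e_j,\psi)=\frac14$. Thus $A(z^{-1}e_j)^2\cdot1=(u_j-\la)(e_j,y_0)^2+\frac14$, and
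\[
\sum_aK_a\,dt^a=\sum_j\frac{e_j^2-\frac14}{2(u_j-\la)}\,du_j .
\]
So the equations $\pa_a\vt[W]=\vt[WK_a]$ are compatible. They are also compatible with \eqref{T3}, because the whole system is pulled back by $(t,\la)\mapsto t-\la\mathbf 1$. They preserve \eqref{T1}. They preserve \eqref{T2} as well, since $\pa_aJ_\alpha=[K_a,J_\alpha]$ by \eqref{ode}. Their solutions give $\pa_aZ_t=-Z_tM_a$, which is the first identity.
\end{proof}

Thus the equations at $t$ are obtained from \eqref{hirota} by summing Taylor series in $t$. We now show that there are as many of them as possible. Let $y_0^j$ be the first variable of $\F_j$.

\begin{lemma}\label{lem:quad}
Let $t$ be semisimple, and let $F$ be an even polynomial of degree at most $2$ such that $\widehat RF$ is admissible. Then $F$ is a linear combination of $1$ and the squares $(y_0^j)^2$.
\end{lemma}

\begin{proof}
Fix $j$ and a path to $u_j$. The vanishing cycle $\beta$ is primitive, so there is a theta function with $c_\nu\ne0$ for some $\nu$ with $\nu(\beta)=\frac12$. By Lemma \ref{lem:fourier}, its value at $\ep=0$ is non-zero and satisfies $\vt[WJ_\beta^2]=\frac14\vt[W]$. So we can choose $W,W'\in\W$ such that $\vt[W]$ and $\vt[W'J_\beta]$ do not vanish at $\ep=0$.

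Take for $\ba$ the product of $W$ and two annihilation operators $A(g)$ from blocks $j$ and $k\ne j$. We get $\vt[W]$ times a mixed second derivative of $F$, which changes sign around $u_j$. Hence all mixed derivatives vanish, and $F=\sum F_k$ with $F_k\in\F_k$. The terms with $k\ne j$ contribute functions holomorphic at $u_j$. So the same is true of $F_j$.

Write the quadratic part of $F_j$ as $\sum c_{kk'}a_{-k-1/2}a_{-k'-1/2}\cdot1$, with $c$ symmetric. Up to annihilation operators,
\[
a_{-k-1/2}=(-\ep)^{-1/2}\sum_{r=0}^kb_r\ep^{-r}A_{k-r}.
\]
Let $P_2$ be the quadratic part of $P_{F_j}$. In it, the coefficient of $\ep^{-1}A_kA_{k'}$ is $-c_{kk'}$, and the coefficient of $A_0^2$ is
\[
q=-\sum_MC_M\ep^{-1-M},\qquad C_M=\sum_{k+k'=M}c_{kk'}b_kb_{k'} .
\]
In the variables $\n,A_1,A_2,\dots$ we have
\[
P_2=q\,\n^2+\n\sum_{m\ge1}q_mA_m+\sum_{m,m'\ge1}q_{mm'}A_mA_{m'} .
\]
By \eqref{heis},
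\[
[A(\xi^{m-1/2}),A_{m'}]=m\delta_{mm'}-(m-\tfrac12)\ep\,\delta_{m-1,m'} .
\]
So there are annihilation operators $d_m\in\bA$ with $[d_m,A_{m'}]=\delta_{mm'}$ for $m,m'\ge1$, and they commute with $\n$. Taking $\ba=Wd_md_{m'}$ shows that $q_{mm'}$ has no pole. Taking $\ba=W'd_m$ and using \eqref{central} then shows that $q_m$ has no pole.

Thus $P_2$ and $q\n^2$ have the same polar part. The coefficients of $\ep^{-1}$ give $c_{kk'}=C_{k+k'}b_kb_{k'}$, whence $C_M=C_M\sum_{k+k'=M}b_k^2b_{k'}^2$. But $\sum_{k+k'=M}b_kb_{k'}=1$, so the sum of the squares is less than $1$ for $M\ge1$. Therefore only $c_{00}$ can be non-zero.
\end{proof}

\begin{theorem}\label{thm:all}
Let $t$ be semisimple. A series $\Phi\in1+\sqrt\hbar\,\F[[\sqrt\hbar]]$ solves the hierarchy at $t$ if and only if $\Phi=\widehat R(\tau_1\cdots\tau_N)$ for some KdV tau-functions $\tau_j\in1+\sqrt\hbar\,\F_j[[\sqrt\hbar]]$.
\end{theorem}

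\begin{proof}
Sufficiency was shown in the proof of Corollary \ref{cor:main}. Conversely, suppose that $\Phi$ is a solution and that
\[
\widehat R^{-1}\Phi=\tau_1\cdots\tau_N+\hbar^{k/2}\delta+\cdots,\qquad k\ge1,
\]
with KdV tau-functions $\tau_j$. Subtracting the equations for the two solutions, we see that $\widehat R$ maps each coefficient in $\x$ of $\delta(\frac{\x+\y}{\sqrt2})+\delta(\frac{\x-\y}{\sqrt2})$ to an admissible polynomial. If $r=\deg\delta\ge2$, Lemma \ref{lem:quad} applies to the even parts of the derivatives of $\delta$ of order $r-2$. It shows that the terms of degree $r$ in $\delta$ are multiples of the powers $(y_0^j)^r$.

The algebra $\widehat{\mathfrak{sl}}_2$ acts on $\F_j$ and preserves the KdV hierarchy \cite[Chapter 14]{Kac}. It contains the constants and the $a_m$. For every $r$ it also contains a mode of its vertex operator which sends $1$ to a polynomial with top term $(y_0^j)^r$. So we can replace $\tau_j$ by $\exp(\hbar^{k/2}Y_j)\tau_j$, with $Y_j\in\widehat{\mathfrak{sl}}_2$, so as to lower the degree of $\delta$. After finitely many steps $\delta=0$. Induction on $k$ finishes the proof.
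\end{proof}

This proves part (b). For part (c), we identify our variables with the Kac--Wakimoto times by the rescaling of \cite{FGM}.

\begin{corollary}\label{cor:kw}
Let $f$ be a simple singularity. Every tau-function $\tau$ of the principal Kac--Wakimoto hierarchy with $\tau(0)\ne0$ satisfies \eqref{hirota}. Conversely, if $\Phi$ is a solution at a semisimple point $t$ as in Theorem \ref{thm:all}, then $\widehat S_t^{-1}\Phi$ satisfies the Kac--Wakimoto hierarchy.
\end{corollary}

\begin{proof}
Since $\Delta<1$, all the $D_k$ have positive weights, and each equation in \eqref{hirota} is a polynomial in them. Let $\pa$ be the derivative along the unit component of $y_0$, and put $U_a=\pa\,\pa_{y_0^a}\log\tau$. Kac--Wakimoto tau-functions are Drinfeld--Sokolov tau-functions \cite[Theorem 4.12]{Wu}. So all second derivatives of $\log\tau$ are universal polynomials in the $\pa^kU_a$ \cite{BDY}. The same is then true of each equation in \eqref{hirota}, divided by $\tau^2$.

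This polynomial vanishes for $\tau=\D$, which solves both hierarchies by \cite{GM,FGM} and Corollary \ref{cor:main}. But for $\D$ the functions $\hbar^{-k/2}\pa^kU_a$, taken modulo $\hbar$, are formal coordinates on the space of $\mathbf q$: their linear parts are the components of $q_k$. Considering the lowest power of $\hbar$, we see that the polynomial is zero.

For the converse, write $\Phi=\widehat R\prod\tau_j$. A Kac--Wakimoto Hirota polynomial composed with $\widehat S_t^{-1}\widehat R$ is a linear functional on $\F_1\otimes\dots\otimes\F_N$. Apply it to $\prod\tau_j^{(2)}(\x,\y)/\tau_j^{(2)}(\x,0)$. The result is a universal power series in the KdV potentials $\pa_{y_0^j}^2\log\tau_j$ and their derivatives in $y_0^j$. By \cite{GM,FGM} it vanishes when $\Phi=\A_t$. In that case the rescaled derivatives are again formal coordinates, so the series is zero.
\end{proof}

\end{document}
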